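\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\C{{\mathbb C}}
\def\calO{{\mathcal O}}\def\calL{{\mathcal L}}\def\calE{{\mathcal E}}\def\calR{{\mathcal R}}
\def\gra{{\mathfrak a}}\def\grb{{\mathfrak b}}\def\grd{{\mathfrak d}}
\def\eps{\varepsilon}
\def\d{{\,{\rm d}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\disc}{disc}

\begin{document}
\title[Ellipsoids over totally real fields]{Lattice points in ellipsoids over totally real number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a totally real field of degree $n$, and attach to each real place an arbitrary positive definite real quadratic form in $k$ variables. The ellipsoid problem over $K$ asks for the error made in counting, by volume, the integral vectors on which these forms are at most $x_1,\ldots,x_n$. With $X=x_1\cdots x_n$, we show that for $k\geq 5$ the error is $O(X^{k/2-1}(\log X)^{n-1})$. This order is attained if the forms are proportional to the conjugates of one form over $K$, and the error is of smaller order in all other cases. In the earlier bound of Rausch the saving in the exponent tends to zero as $n$ grows.\par
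As an application we prove the analogue over $K$ of the Davenport--Lewis conjecture on the values of irrational definite forms in at least five variables.
\end{abstract}

\maketitle

\section{Introduction}
Let $K$ be a totally real number field of degree $n$ with ring of integers $\calO$. We identify an element of $K$ with the vector of its conjugates, so that $K\subset\R^n$ and $K^k\subset V=(\R^k)^n$. Let $M\subset K^k$ be a finitely generated $\calO$-module of rank $k$, for instance $M=\calO^k$. Let $Q_1,\ldots,Q_n$ be positive definite real quadratic forms in $k$ variables, and for $v=(v_1,\ldots,v_n)\in V$ put $Q(v)=(Q_1(v_1),\ldots,Q_n(v_n))$. Given a centre $a\in V$ and $x\in\R_{>0}^n$, we consider the counting function
\begin{equation*}
A(x)=\sharp\{\nu\in M: Q_p(\nu_p+a_p)\leq x_p\mbox{ for }1\leq p\leq n\}.
\end{equation*}
Set $X=x_1\cdots x_n$ and write $d(M)$ for the covolume of $M$ in $V$. The ellipsoid problem over $K$ is to find the order of magnitude of
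\begin{equation*}
P(x)=A(x)-\kappa X^{k/2},\qquad \kappa=\frac{1}{d(M)}\prod_{p=1}^n\frac{\pi^{k/2}}{\Gamma(k/2+1)\sqrt{\det Q_p}},
\end{equation*}
as $X\to\infty$. We call $Q$ \emph{rational} if there is some $c\in\R_{>0}^n$ such that the coordinatewise product $cQ(\nu)$ lies in $K$ for all $\nu\in K^k$, and \emph{irrational} otherwise.\par

For $K=\Q$ this is a classical question. Landau \cite{Lan15} proved $P(x)\ll x^{k/2-k/(k+1)}$ for every form. For rational forms in $k\geq5$ variables the true order is $x^{k/2-1}$, by work of Walfisz and Landau (see \cite{Lan24}). The same upper bound for arbitrary real forms came much later. It is due to Bentkus and G\"otze \cite{BG97}, \cite{BG99} for $k\geq 9$ and to G\"otze \cite{Goe04} for $k\geq5$. These authors also showed that $P(x)=o(x^{k/2-1})$ for irrational forms. This settled the conjecture of Davenport and Lewis \cite{DL72} that the gaps between the values of such a form tend to zero. A different proof, which covers indefinite forms too, was given by Buterus, G\"otze, Hille and Margulis \cite{BGHM}.\par

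Over number fields, problems of this type go back to Siegel \cite{Sie36}, and sums of two squares were treated by Schaal \cite{Sch62}, \cite{Sch65}. The general ellipsoid problem was studied by Rausch \cite{Rau91}, \cite{Rau92}, who proved both upper bounds and $\Omega$-results. In the present setting his upper bound reads
\begin{equation}\label{rausch}
P(x)\ll X^{\frac k2-\frac{k}{n(k-1)+2}+\eps}.
\end{equation}
For $n=1$ this is Landau's exponent, but for large $k$ the saving over the main term is only about $X^{1/n}$. To our knowledge (\ref{rausch}) has remained the best bound for general $Q$ when $n\geq2$. We show that the correct exponent does not depend on the field.

\begin{theorem}\label{thm1}
Let $X\geq2$. If $k\geq5$, then
\begin{equation*}
P(x)\ll X^{k/2-1}(\log X)^{n-1}.
\end{equation*}
If $k=3$ or $k=4$, then $P(x)\ll X^{k/4+\eps}$ for every $\eps>0$. The implied constants depend only on $K$, $M$, $Q$ and $\eps$.
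\end{theorem}

The next result shows that the power of the logarithm is correct as well, and identifies the forms for which the bound is attained.

\begin{theorem}\label{thm2}
{\rm (i)} If $k\geq3$, $Q$ is rational and $a\in K^k$, then
\begin{equation*}
\limsup_{X\to\infty}\frac{|P(x)|}{X^{k/2-1}(\log X)^{n-1}}>0.
\end{equation*}
{\rm (ii)} If $k\geq5$ and $Q$ is irrational, then $P(x)=o(X^{k/2-1}(\log X)^{n-1})$ as $X\to\infty$, uniformly in $a$.
\end{theorem}

Thus Theorem \ref{thm1} is best possible over every totally real field when $k\geq5$, and its exponent is best possible when $k=4$. For $k=3$ it gives Landau's exponent $3/4$ in every degree, which we do not claim to be optimal.\par

Borel and Prasad \cite{BP92} extended Margulis' theorem on the Oppenheim conjecture to isotropic forms over number fields. Our estimates give a counterpart for totally definite forms, which is the Davenport--Lewis conjecture over $K$.

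\begin{theorem}\label{thm3}
Let $k\geq5$, let $Q$ be irrational and fix $\delta_1,\ldots,\delta_n>0$. As $\min_p x_p\to\infty$ we have
\begin{equation*}
\sharp\{\nu\in M: x_p<Q_p(\nu_p+a_p)\leq x_p+\delta_p\mbox{ for all }p\}\sim\Big(\frac k2\Big)^n\kappa\,\delta_1\cdots\delta_n\,X^{k/2-1}.
\end{equation*}
\end{theorem}

No relation between the sizes of the $x_p$ is assumed in any of the three theorems.\par

The upper bounds rest on a mean value estimate for a theta series on the product of $n$ upper half planes. We need it over boxes of every shape, without the loss of even a logarithm. As in \cite{Goe04} and \cite{BGHM}, we bound the theta series by the height of an auxiliary lattice. The main new point is to define this height through $\calO$-submodules only and to average it over one place at a time. Each place then behaves as in the case $K=\Q$, and the resulting bound involves only the volume of the box. The averaging builds on the method of Eskin, Margulis and Mozes \cite{EMM98}.\par

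The factor $(\log X)^{n-1}$ is familiar from the problem of counting elements of $\calO$ in a box. There Skriganov \cite{Skr94} obtained an error of this order, and Levin \cite{Lev15} showed that it cannot be improved. Like Skriganov we decompose dyadically in each coordinate, and like Levin we derive the lower bound from the non-vanishing of a Hecke $L$-value.\par

\medskip
Section 2 collects some facts on lattices, and section 3 contains a smoothing inequality. The mean value estimate at a single place is proved in section 4. We apply it to theta series in section 5 and refine the outcome for irrational forms in section 6. Section 7 gives the lower bound for rational forms, and the proofs of the theorems are completed in section 8. The last section contains examples and a comparison with the case $K=\Q$.

\section{Notation and preliminaries}
We assume throughout that $k\geq3$. Products, quotients, powers and inequalities of vectors with $n$ coordinates are understood coordinatewise. For $z\in\C^n$ we write $Nz=z_1\cdots z_n$ and $\Tr z=z_1+\cdots+z_n$. For $j\in\Z_{\geq0}^n$ we put $|j|=j_1+\cdots+j_n$; elsewhere $|\cdot|$ is the Euclidean norm. We set $e(t)=e^{2\pi it}$ and $\widehat\mu(\xi)=\int e(\xi\cdot s)\d\mu(s)$, with the same convention for functions. The different of $K$ is $\grd$. Implied constants may depend on $K$, $M$ and $Q$. Except in section 7 they do not depend on $a$.\par

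The algebra $\R^n\supset K$ acts on $(\R^m)^n$ by $tv=(t_1v_1,\ldots,t_nv_n)$. An \emph{$\calO$-lattice} is a lattice $\calL\subset(\R^m)^n$ that is stable under $\calO$. Since $\calO$ acts by symmetric matrices, the dual lattice $\calL^*$ is again an $\calO$-lattice. The rank of an $\calO$-submodule $\Delta\subset\calL$ is $i=\dim_K(\Delta\otimes\Q)$. Its real span is a free module of rank $i$ over $K\otimes\R=\R^n$, and hence
\begin{equation}\label{span}
\R\Delta=W_1\times\cdots\times W_n,\qquad W_p\subset\R^m,\quad\dim W_p=i.
\end{equation}
We write $d(\Delta)$ for the covolume of $\Delta$ in $\R\Delta$, with $d(0)=1$, and call $\Delta$ primitive if $\Delta=\calL\cap\R\Delta$. For primitive $\Delta,\Delta'$ put $\Delta\vee\Delta'=\calL\cap(\R\Delta+\R\Delta')$. Then by \cite[Lemma 5.6]{EMM98} one has
\begin{equation}\label{submod}
d(\Delta\cap\Delta')\,d(\Delta\vee\Delta')\leq d(\Delta)\,d(\Delta').
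\end{equation}
We define
\begin{equation*}
\alpha(\calL)=\max_\Delta d(\Delta)^{-1},\qquad\rho(\calL)=\sum_{\gamma\in\calL}e^{-\pi|\gamma|^2/2}.
\end{equation*}
The maximum is over all $\calO$-submodules. It is at least $1$ and is attained at a primitive one.

\begin{lemma}\label{lattice}
Let $\calL\subset(\R^m)^n$ be an $\calO$-lattice. Then $\rho(\calL)\asymp\alpha(\calL)$, and every non-zero $\gamma\in\calL$ satisfies $\prod_p|\gamma_p|\gg\alpha(\calL)^{-1}$. The constants depend only on $K$ and $m$.
\end{lemma}

\begin{proof}
The second claim follows from $d(\calO\gamma)=\disc(K)^{1/2}\prod_p|\gamma_p|$.\par
Let $\lambda_1\leq\cdots\leq\lambda_{mn}$ be the successive minima of $\calL$ and put $\Pi=\prod_l\max(1,\lambda_l^{-1})$. The number of points of $\calL$ of length at most $r$ is $\asymp\prod_l\max(1,r/\lambda_l)$, so that $\rho(\calL)\asymp\Pi$. Minkowski's second theorem, applied to $\Delta$, gives $d(\Delta)^{-1}\ll\Pi$ for every submodule $\Delta$.\par
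For the reverse inequality choose $\gamma^{(1)},\ldots,\gamma^{(m)}$ in turn, taking for $\gamma^{(i)}$ a shortest vector of $\calL$ outside the $K$-span of its predecessors. That span has dimension $(i-1)n$ over $\Q$, whence $\lambda_{(i-1)n+1}\geq|\gamma^{(i)}|$. Let $\Delta$ be the submodule generated by those $\gamma^{(i)}$ that have length less than $1$. Hadamard's inequality gives
\begin{equation*}
d(\Delta)\ll\prod_{|\gamma^{(i)}|<1}|\gamma^{(i)}|^n\leq\Pi^{-1}.\qedhere
\end{equation*}
\end{proof}

\section{A smoothing inequality}
Let $g(s)=e^{\pi s}$ for $s\leq1$ and $g(s)=0$ for $s>1$, and put $G(s)=\prod_pg(s_p)$ for $s\in\R^n$. For $j\in\Z_{\geq0}^n$ let $R_j$ be the set of $\xi\in\R^n$ with
\begin{equation*}
|\xi_p|\leq1\quad\mbox{if }j_p=0,\qquad 2^{j_p-1}<|\xi_p|\leq2^{j_p}\quad\mbox{if }j_p\geq1.
\end{equation*}
We need an inequality of Esseen's type in which only the sets $R_j$ with $|j|\leq J$ occur. It follows from the dyadic decomposition that is standard in hyperbolic cross approximation (see \cite{DTU18}).\par
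Let $\omega$ be the convolution of $(1+u^2)^{-1}$ with $(\sin\pi u/\pi u)^2$. Then $\omega(u)\asymp(1+|u|)^{-2}$, and $\widehat\omega$ is bounded and supported in $[-1,1]$.

\begin{lemma}\label{smooth}
Let $\mu_0,\mu_1$ be finite positive measures on $\R^n$ with $\widehat\mu_0$ integrable, and put $I(j)=\int_{R_j}|\widehat\mu_1-\widehat\mu_0|\d\xi$. For every integer $J\geq1$ one has
\begin{equation*}
\int G\d(\mu_1-\mu_0)\ll_n\sum_{|j|\leq J}2^{-|j|}I(j)+2^{-J}J^{n-1}\Vert\widehat\mu_0\Vert_1.
\end{equation*}
\end{lemma}

\begin{proof}
Fix a real even Schwartz function $\varphi$ with $\widehat\varphi=1$ on $[-1/2,1/2]$ and $\widehat\varphi=0$ outside $[-1,1]$. Put $g_{-1}=0$, and for $l\geq0$ set
\begin{equation*}
g_l(s)=\int g(s-2^{-l}u)\varphi(u)\d u,\qquad f_l=g_l-g_{l-1},\qquad r_l=g-g_{l-1}.
\end{equation*}
For $s\neq1$ and all real $h$ we have
\begin{equation*}
g(s-h)-g(s)+hg'(s)\ll h^2|s-1|^{-2}.
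\end{equation*}
If $|h|\leq|s-1|/2$ this is Taylor's formula, and otherwise it follows from $g\ll1$ and $g'(s)\ll|s-1|^{-1}$. Since $g$ is bounded, $\int\varphi=1$ and $\int u\varphi(u)\d u=0$, we deduce that
\begin{equation}\label{pointwise}
|r_l(s)|+|f_l(s)|\ll(1+2^l|s-1|)^{-2}\ll\omega(2^l(s-1)).
\end{equation}
Here the bound for $r_0=g$ is clear, and we have used $f_l=r_l-r_{l+1}$.\par
For every $J'\geq1$ we have $g=f_0+\cdots+f_{J'-1}+r_{J'}$. We insert this into one factor of $G$ after the other, taking $J'=J-j_1-\cdots-j_{m-1}$ in the $m$th step. This gives
\begin{equation*}
G(s)=\sum_{|j|<J}\prod_{p=1}^nf_{j_p}(s_p)+\sum_{m=1}^n\sum_{\substack{j_1+\cdots+j_m=J\\ j_m\geq1}}\Big(\prod_{p<m}f_{j_p}(s_p)\Big)r_{j_m}(s_m)\prod_{p>m}g(s_p).
\end{equation*}
Call the two parts $G_1$ and $G_2$.\par
We have $\widehat g(\xi)\ll(1+|\xi|)^{-1}$. The function $\widehat f_l$ vanishes for $|\xi|>2^l$, and if $l\geq1$ also for $|\xi|<2^{l-2}$. Hence $\widehat G_1(\xi)\ll\prod_p(1+|\xi_p|)^{-1}$, and $\widehat G_1$ vanishes outside the sets $R_j$ with $|j|<J$. Fourier inversion yields
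\begin{equation*}
\int G_1\d(\mu_1-\mu_0)\ll\sum_{|j|<J}2^{-|j|}I(j).
\end{equation*}
By (\ref{pointwise}) we have $|G_2|\ll\sum_{|j|=J}\Omega_j$, where $\Omega_j(s)=\prod_p\omega(2^{j_p}(s_p-1))$. The Fourier transform of $\Omega_j$ is $O(2^{-J})$ and is supported in $\bigcup_{i\leq j}R_i$. Writing $\mu_1+\mu_0=(\mu_1-\mu_0)+2\mu_0$ we obtain
\begin{equation*}
\int|G_2|\d(\mu_1+\mu_0)\ll2^{-J}\sum_{|j|=J}\Big(\sum_{i\leq j}I(i)+\Vert\widehat\mu_0\Vert_1\Big).
\end{equation*}
For given $i$ there are at most $(J-|i|+1)^{n-1}\ll2^{J-|i|}$ indices $j\geq i$ with $|j|=J$, and the lemma follows.
\end{proof}

\section{Mean value estimates}
In this section $\calL$ is any $\calO$-lattice in $V\times V=(\R^{2k})^n$, and implied constants do not depend on $\calL$. Write the elements of $V\times V$ as $(h,w)$ and fix a place $p$. For $T>0$ and $t\in\R$ let $D_T=D_T^{(p)}$ and $U_t=U_t^{(p)}$ act at this place by
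\begin{equation*}
D_T(h_p,w_p)=(T^{-1/2}h_p,T^{1/2}w_p),\qquad U_t(h_p,w_p)=(h_p,th_p+w_p),
\end{equation*}
and trivially at the other places. These maps belong to an action of ${\rm SL}_2(\R)$ which commutes with $\calO$, and they satisfy
\begin{equation}\label{commute}
D_TU_{t+s/S}=D_{T/S}U_sD_SU_t.
\end{equation}
It is convenient to normalise covolumes by setting
\begin{equation*}
\eta(\Delta)=d(\Delta)^{-2/k},\qquad H(\calL)=\max_{\Delta\subset\calL}\eta(\Delta)=\alpha(\calL)^{2/k}.
\end{equation*}
Let $\Delta$ have rank $i$, and let $\mathbf e\in\bigwedge^i\R^{2k}$ be a unit vector spanning $\bigwedge^iW_p$, with $W_p$ as in (\ref{span}). Then
\begin{equation}\label{wedge}
d(D_TU_t\Delta)=|D_TU_t\mathbf e|\,d(\Delta).
\end{equation}
On $\bigwedge^i\R^{2k}$ the map $D_T$ is diagonal, with entries $T^{l/2}$ where $|l|\leq\min(i,2k-i)$. Hence for $T\geq1$ and $|t|\leq1$ we have
\begin{equation}\label{lip}
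T^{-1}\eta(\Delta)\leq\eta(D_T\Delta)\leq T\eta(\Delta),\qquad\eta(U_t\Delta)\asymp\eta(\Delta),
\end{equation}
and moreover
\begin{equation}\label{offrank}
\eta(D_TU_t\Delta)\ll T^{1-1/k}H(\calL)\qquad\mbox{if }\Delta\subset\calL\mbox{ has rank }i\neq k.
\end{equation}
We begin with a single submodule.

\begin{lemma}\label{single}
For $T\geq1$ and $Y>0$ one has
\begin{equation*}
\meas\{t\in[0,1]:\eta(D_TU_t\Delta)\geq Y\eta(\Delta)\}\ll Y^{-1},
\end{equation*}
and
\begin{equation*}
\int_0^1\eta(D_TU_t\Delta)\d t\ll\log(2T)\,\eta(\Delta).
\end{equation*}
\end{lemma}

\begin{proof}
Fix a decomposition of $\bigwedge^i\R^{2k}$ into irreducible representations of ${\rm SL}_2(\R)$. In one of them, of dimension $m+1\leq k+1$ say, the component $\mathbf e'$ of $\mathbf e$ has length $\gg1$. Let $f(t)$ be the coordinate of $U_t\mathbf e'$ along the highest weight vector, on which $D_T$ acts by $T^{m/2}$. The map $\mathbf e'\mapsto f$ is a linear isomorphism onto the polynomials of degree at most $m$. Thus $f$ has a coefficient of size $\gg1$.\par
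If $t$ lies in the set in question, then $|D_TU_t\mathbf e'|\ll Y^{-k/2}$ by (\ref{wedge}). The left hand side is $\gg T^{m/2}|f(t)|$, and it is also $\gg T^{-m/2}$. On multiplying these two bounds we find that $|f(t)|\ll Y^{-k}$. By Lagrange interpolation this holds on a subset of $[0,1]$ of measure $O(Y^{-1})$.\par
The second claim follows from the first, since the integrand is $O(T\eta(\Delta))$ by (\ref{lip}).
\end{proof}

Next we pass to the maximum over all submodules, at first with a small loss. This step is the argument of \cite[\S5]{EMM98}, arranged with a maximum as in Benoist and Quint \cite{BQ12}.

\begin{lemma}\label{crude}
For $T\geq1$ and $\eps>0$ one has
\begin{equation*}
\int_0^1H(D_TU_t\calL)\d t\ll_\eps T^\eps H(\calL).
\end{equation*}
\end{lemma}

\begin{proof}
Let $B\geq3$ be a constant, to be fixed below. Choose $C_B\geq1$ such that for $t\in[0,1]$ the map $D_BU_t$ changes each $\eta(\Delta)$ by a factor between $C_B^{-1}$ and $C_B$. Put $\delta=C_B^{-2}/2$. For primitive $\Delta\subset\calL$ of rank $i$ define
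\begin{equation*}
\phi(\Delta)=\delta^{i(2k-i)}\eta(\Delta),\qquad\Phi(\calL)=\max_\Delta\phi(\Delta),
\end{equation*}
so that $\Phi\asymp_BH$. If $\Delta\neq\Delta'$ are primitive of the same rank $i$, then $\Delta\cap\Delta'$ and $\Delta\vee\Delta'$ have ranks $i-l$ and $i+l$ for some $l\geq1$. By (\ref{submod}),
\begin{equation*}
\phi(\Delta)\phi(\Delta')\leq\delta^{2l^2}\phi(\Delta\cap\Delta')\phi(\Delta\vee\Delta')\leq\delta^2\Phi(\calL)^2.
\end{equation*}
So in each rank at most one primitive $\Delta$ satisfies $\phi(\Delta)\geq C_B^{-2}\Phi(\calL)$. For every $t\in[0,1]$ the maximum $\Phi(D_BU_t\calL)$ is at least $C_B^{-1}\Phi(\calL)$, and hence it is attained at the image of one of these at most $2k+1$ submodules. Lemma \ref{single} now gives
\begin{equation*}
\int_0^1\Phi(D_BU_t\calL)\d t\leq(C\log B)\,\Phi(\calL),
\end{equation*}
with $C$ depending only on $k$. We fix $B$ so large that $C\log B\leq B^\eps$.\par
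We iterate this inequality $m\geq1$ times. By (\ref{commute}) the result is
\begin{equation*}
\int_{[0,1]^m}\Phi(D_{B^m}U_{t_0+t_1/B+\cdots+t_{m-1}/B^{m-1}}\calL)\d t_0\ldots\d t_{m-1}\leq B^{m\eps}\Phi(\calL).
\end{equation*}
For any $t_1,\ldots,t_{m-1}$, the subscript of $U$ runs through an interval containing $[1/2,1]$ as $t_0$ varies. Therefore $\int_{1/2}^1\Phi(D_{B^m}U_t\calL)\d t\leq B^{m\eps}\Phi(\calL)$. The same bound for $U_{-1/2}\calL$ takes care of $[0,1/2]$. It remains to choose $m$ with $B^{m-1}\leq T<B^m$ and to use (\ref{lip}).
\end{proof}

For higher moments the loss can be removed. When $K=\Q$, an estimate of the following kind is proved in \cite{BGHM} by means of spherical functions. We argue instead that a large value of $H$ is caused by a submodule which is already isolated at a much smaller scale.

\begin{lemma}\label{sharp}
For $T\geq1$ and $\beta>1$ one has
\begin{equation*}
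\int_0^1H(D_TU_t\calL)^\beta\d t\ll_\beta T^{\beta-1}H(\calL)^\beta.
\end{equation*}
\end{lemma}

\begin{proof}
Write $H_0=H(\calL)$, and for $Y\geq1$ let $E$ be the set of $t\in[0,1]$ with $H(D_TU_t\calL)\geq TH_0/Y$. We claim that for every $\eps>0$,
\begin{equation}\label{level}
\meas(E)\ll_\eps Y^{1+k\eps}T^{-1}.
\end{equation}
Since $H(D_TU_t\calL)\ll TH_0$, the lemma then follows on taking $k\eps<\beta-1$ and summing over $Y=1,2,4,\ldots$\par
Let $S=\lceil C_0Y^k\rceil$, where $C_0$ is large in terms of $k$. If $T\leq S$, then (\ref{level}) follows from Lemma \ref{crude} and Markov's inequality. So let $T>S$, and divide $[0,1]$ into $S$ intervals $I$ of length $1/S$. Let $t_I$ be the left endpoint of $I$ and put $g_I=D_SU_{t_I}$.\par
For $t=t_I+s/S\in E\cap I$ choose a primitive $\Delta_t\subset\calL$ with $\eta(D_TU_t\Delta_t)\geq TH_0/Y$. By (\ref{commute}) we have $D_TU_t=D_{T/S}U_sg_I$, and so (\ref{lip}) gives
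\begin{equation*}
\eta(g_I\Delta_t)\gg SH_0/Y\geq C_0^{1/k}S^{1-1/k}H_0.
\end{equation*}
As $C_0$ is large, (\ref{offrank}) shows that $\Delta_t$ has rank $k$. Suppose that $\Delta_t\neq\Delta_{t'}$ for some $t,t'\in E\cap I$. Then neither $\Delta_t\cap\Delta_{t'}$ nor $\Delta_t\vee\Delta_{t'}$ has rank $k$, and (\ref{submod}) and (\ref{offrank}) give
\begin{equation*}
\eta(g_I\Delta_t)\,\eta(g_I\Delta_{t'})\ll(S^{1-1/k}H_0)^2.
\end{equation*}
This is again impossible for large $C_0$. Hence one submodule $\Delta$ serves for all $t\in E\cap I$.\par
We apply the first part of Lemma \ref{single} to $g_I\Delta$, with $T/S$ in place of $T$. Since $D_SU_t=U_sg_I$ for $t\in I$, we obtain
\begin{equation*}
\meas(E\cap I)\ll\frac1S\cdot\frac{Y}{TH_0}H(g_I\calL)\ll\frac{Y}{TH_0}\int_IH(D_SU_t\calL)\d t.
\end{equation*}
Summing over $I$ and using Lemma \ref{crude}, we get $\meas(E)\ll YS^\eps/T$, which proves (\ref{level}).
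\end{proof}

\section{Theta series}
After a linear change of variables at each place we may assume that $Q_p(v_p)=|v_p|^2$. The module $M$ then becomes an $\calO$-lattice $\Lambda\subset V$, and we still write $a$ for the centre. For $z=t+iy$ with $t\in\R^n$ and $y\in\R_{>0}^n$ put
\begin{equation*}
\theta(z)=\sum_{v\in\Lambda+a}e^{\pi i\Tr(zQ(v))},\qquad\theta_0(z)=\frac1{d(\Lambda)}\int_Ve^{\pi i\Tr(zQ(v))}\d v,
\end{equation*}
so that $|\theta_0(z)|=d(\Lambda)^{-1}|Nz|^{-k/2}$. We attach to $z$ the $\calO$-lattice
\begin{equation*}
\calL(z)=\{(y^{1/2}h,\,y^{-1/2}(th+w)):h\in\Lambda,\ w\in\Lambda^*\}=\prod_pD_{1/y_p}^{(p)}U_{t_p}^{(p)}(\Lambda\times\Lambda^*),
\end{equation*}
and write $H(z)=H(\calL(z))$. The first lemma is Weyl's inequality in the form used in \cite{Goe04} and \cite{BGHM}.

\begin{lemma}\label{weyl}
One has $\theta(z)\ll(H(z)/Ny)^{k/4}$.
\end{lemma}

\begin{proof}
Expand $|\theta(z)|^2$ and write the two summation variables as $m\pm h/2$. This gives
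\begin{equation*}
|\theta(z)|^2=\sum_{h\in\Lambda}e^{-\pi|y^{1/2}h|^2/2}\sum_{m\in\Lambda+a+h/2}e^{-2\pi|y^{1/2}m|^2}e(\langle th,m\rangle).
\end{equation*}
By Poisson summation the inner sum is
\begin{equation*}
\ll(Ny)^{-k/2}\sum_{w\in\Lambda^*}e^{-\pi|y^{-1/2}(th+w)|^2/2}.
\end{equation*}
Thus $|\theta(z)|^2\ll(Ny)^{-k/2}\rho(\calL(z))$, and Lemma \ref{lattice} completes the proof.
\end{proof}

We next locate points from which the averaging can be started. It matters that the conditions involve only norms.

\begin{lemma}\label{base}
If $Ny\asymp1$ or $Ny\asymp|Nz|^2$, then $H(z)\ll1$.
\end{lemma}

\begin{proof}
Let $\gamma\in\calL(z)$ correspond to $(h,w)\neq(0,0)$. Then
\begin{equation*}
|\gamma_p|^2=y_p^{-1}\big(|z_p|^2|h_p|^2+2t_p\langle h_p,w_p\rangle+|w_p|^2\big)\geq\max\big(y_p|h_p|^2,\ y_p|z_p|^{-2}|w_p|^2\big).
\end{equation*}
We use the second part of Lemma \ref{lattice} for $\Lambda$ and $\Lambda^*$. The product $\prod_p|\gamma_p|^2$ is $\gg Ny$ if $h\neq0$, and it is $\gg(Ny)^{-1}$ if $h=0$. Likewise it is $\gg Ny/|Nz|^2$ if $w\neq0$, and it is $\gg|Nz|^2/Ny$ if $w=0$. Under either hypothesis we conclude that $|\gamma|\gg1$. Hence $\rho(\calL(z))\ll1$, which is the claim by Lemma \ref{lattice}.
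\end{proof}

Now let $x$ be given with $X\geq2$, and take $y=1/x$. For $j\in\Z_{\geq0}^n$ put
\begin{equation*}
\tau_p=2^{j_p}y_p,\qquad\lambda=\lambda(j)=N\tau=2^{|j|}/X,\qquad\calR_j=\{2y\xi:\xi\in R_j\}.
\end{equation*}
The set $\calR_j$ is a union of $O(1)$ boxes with side lengths $\tau_p$, and $|t_p+iy_p|\asymp\tau_p$ for $t\in\calR_j$. We write $\langle F\rangle_j$ for the mean value of $F(t+iy)$ over $t\in\calR_j$, and set
\begin{equation*}
\calE(j)=\langle|\theta-\theta_0|\rangle_j.
\end{equation*}

\begin{lemma}\label{boxmean}
If $\beta>1$ and $\lambda\geq X^{-1/2}$, then
\begin{equation*}
\langle H^\beta\rangle_j\ll_\beta\big(X\min(1,\lambda^2)\big)^{\beta-1}.
\end{equation*}
\end{lemma}

\begin{proof}
We have $Ny\leq\min(1,\lambda^2)\leq N\tau$. By continuity there is some $\sigma\in\R_{>0}^n$ with $y\leq\sigma\leq\tau$ and $N\sigma=\min(1,\lambda^2)$. Cover $\calR_j$ by $O(N\tau/N\sigma)$ boxes $t'+\sigma[0,1]^n$ with $t'$ in the closure of $\calR_j$. For $z'=t'+i\sigma$ we have $|z'_p|\asymp\tau_p$, and hence $|Nz'|\asymp\lambda$. Lemma \ref{base} shows that $H(z')\ll1$.\par
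By (\ref{commute}),
\begin{equation*}
\calL(t'+\sigma s+iy)=\prod_pD_{\sigma_p/y_p}^{(p)}U_{s_p}^{(p)}\calL(z').
\end{equation*}
Since Lemma \ref{sharp} is uniform in the lattice, we may apply it to $s_1,\ldots,s_n$ in succession. We obtain
\begin{equation*}
\int_{[0,1]^n}H(t'+\sigma s+iy)^\beta\d s\ll\prod_p(\sigma_p/y_p)^{\beta-1}H(z')^\beta\ll(XN\sigma)^{\beta-1}.
\end{equation*}
The lemma follows on summing over the boxes.
\end{proof}

\begin{lemma}\label{Ej}
If $k\geq5$, then for all $j$ one has
\begin{equation*}
\calE(j)\ll X^{k/4}+X^{k/2-1}\min(1,\lambda)^{k/2-2}.
\end{equation*}
If $k=3$ or $k=4$, then $\calE(j)\ll_\eps X^{k/4+\eps}$.
\end{lemma}

\begin{proof}
Suppose first that $\lambda<X^{-1/2}$. Let $t\in\calR_j$ and put $y'_p=y_p/|z_p|^2$, so that $Ny'\asymp(X\lambda^2)^{-1}\geq1$. Poisson summation gives
\begin{equation*}
\theta(z)-\theta_0(z)\ll|Nz|^{-k/2}\sum_{0\neq w\in\Lambda^*}e^{-\pi|y'^{1/2}w|^2}.
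\end{equation*}
By Lemma \ref{lattice} for $\Lambda^*$, every non-zero vector of $y'^{1/2}\Lambda^*$ has length $\gg(Ny')^{1/2n}$. The last sum therefore decays faster than any power of $Ny'$, and we get
\begin{equation*}
\theta(z)-\theta_0(z)\ll\lambda^{-k/2}(X\lambda^2)^{k/4}=X^{k/4}.
\end{equation*}
Now let $\lambda\geq X^{-1/2}$. Then $\theta_0\ll\lambda^{-k/2}\leq X^{k/4}$ on $\calR_j$, and Lemma \ref{weyl} gives
\begin{equation}\label{EH}
\calE(j)\ll X^{k/4}+X^{k/4}\langle H^{k/4}\rangle_j.
\end{equation}
For $k\geq5$ we apply Lemma \ref{boxmean} with $\beta=k/4$. For $k\leq4$ we use $H\geq1$ and apply it with $\beta=1+\eps$.
\end{proof}

\section{Theta series II}
For irrational forms we can improve on Lemma \ref{Ej} when $\lambda$ is of size about $1$ and all the $j_p$ are large.

\begin{lemma}\label{irr}
Let $k\geq5$, let $Q$ be irrational and fix $Z\geq1$. Then $\calE(j)=o(X^{k/2-1})$ as $\min_pj_p\to\infty$, uniformly in $a$ and in all $x$ with $Z^{-1}\leq\lambda(j)\leq Z$.
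\end{lemma}

\begin{proof}
Under these conditions $X\to\infty$, so that eventually $\lambda\geq X^{-1/2}$. By (\ref{EH}) and Lemma \ref{boxmean} with $\beta=9/8<k/4$ we have
\begin{equation*}
\calE(j)\ll X^{k/4}+X^{k/2-1}\Big(\sup_{t\in\calR_j}H(t+iy)Ny\Big)^{k/4-9/8}.
\end{equation*}
It is enough to show that the supremum, which does not involve $a$, tends to zero.\par
Suppose not. Then there are $c>0$ and a sequence of points $z=t+iy$ along which
\begin{equation*}
|Nt|\asymp_Z1,\qquad\max_py_p/|t_p|\to0,\qquad H(z)Ny\geq c.
\end{equation*}
For a totally positive unit $u$ we have $\calL(u^2z)=\calL(z)$, as one sees on replacing $(h,w)$ by $(u^{-1}h,uw)$. By Dirichlet's unit theorem we may thus assume that $|t_p|\asymp_Z1$ for every $p$. Then $y\to0$, and on a subsequence $t\to t^*$ with $Nt^*\neq0$.\par
Fix $Y\in(0,1]$, and write $Y$ also for $(Y,\ldots,Y)$. Eventually $y\leq Y$, and then (\ref{lip}) gives $H(t+iY)\geq Y^{-n}H(z)Ny\geq cY^{-n}$. We express this in terms of $\rho$ by Lemma \ref{lattice} and pass to the limit. It follows that for all $Y\in(0,1]$,
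\begin{equation}\label{large}
\sum_{h\in\Lambda}e^{-\pi Y|h|^2/2}F_Y(h)\gg_cY^{-nk/2},\qquad\mbox{where}\quad F_Y(h)=\sum_{w\in\Lambda^*}e^{-\pi|t^*h+w|^2/2Y}.
\end{equation}

Assume that $t^*h_0$ has infinite order in $V/\Lambda^*$ for some $h_0\in\Lambda$. Given an integer $B\geq2$, choose $\delta>0$ with $\dist(lt^*h_0,\Lambda^*)>2\delta$ for $1\leq l<B$. For each $h$, at most one of the points $t^*(h+lh_0)$ with $0\leq l<B$ is within $\delta$ of $\Lambda^*$. We always have $F_Y(h)\ll1$, and $F_Y(h)\to0$ as $Y\to0$, uniformly for $\dist(t^*h,\Lambda^*)>\delta$. So if $Y$ is small enough in terms of $B$, then for all $h\in\Lambda$,
\begin{equation*}
\sum_{0\leq l<B}F_Y(h+lh_0)\ll1\qquad\mbox{and}\qquad\max_{0\leq l<B}e^{-\pi Y|h+lh_0|^2/2}\ll e^{-\pi Y|h|^2/4},
\end{equation*}
with constants independent of $B$. Replace $h$ by $h+lh_0$ in (\ref{large}) and average over $l$. This bounds the sum by $O(B^{-1}Y^{-nk/2})$, a contradiction for large $B$.\par
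Hence $qt^*\Lambda\subset\Lambda^*$ for some positive integer $q$. For $v\in\Lambda$ and $b\in\calO$ we then have $\Tr(bqt^*Q(v))=\langle qt^*v,bv\rangle\in\Z$. This means that $qt^*Q(v)\in\grd^{-1}\subset K$. Multiplying $t^*$ by an element of $K$ with the same signs, we see that $Q$ is rational, contrary to our assumption.
\end{proof}

\section{Rational forms}
Here we prove the lower bound. We average $P$ against a character which is constant on the cosets of an ideal containing all values of $Q$. The average of $A$ then factorises exactly, and no information on the singular series is needed.

\begin{lemma}\label{lower}
Let $Q$ be rational and $a\in K^k$. Then the estimate $P(x)=o(X^{k/2-1}(\log X)^{n-1})$ as $X\to\infty$ is false.
\end{lemma}

\begin{proof}
Fix a prime $\ell\equiv3\pmod4$ which is unramified in $K$. The quadratic character of $K'=K(\sqrt{-\ell})$ over $K$ is given on ideals by the Legendre symbol $\chi(\gra)=\big(\frac{N\gra}{\ell}\big)$, and $L(s,\chi)=\zeta_{K'}(s)/\zeta_K(s)$. Both fields have unit rank $n-1$, so both zeta functions have order exactly $n-1$ at $s=0$. Therefore
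\begin{equation}\label{nonvan}
L(0,\chi)\neq0.
\end{equation}
Let $\grb$ run through integral ideals prime to $\ell$ that represent the narrow ideal classes. Let $\grb^+$ be the set of totally positive elements of $\grb$, let $U^+$ be the group of totally positive units, and put $\psi(\xi)=\big(\frac{N\xi}{\ell}\big)$ for $\xi\in\calO$. For $\Re s>1$ we have
\begin{equation}\label{classes}
L(s,\chi)=\sum_\grb\chi(\grb)(N\grb)^sL_\grb(s),\qquad L_\grb(s)=\sum_{\xi\in\grb^+/U^+}\psi(\xi)(N\xi)^{-s}.
\end{equation}
The function $\psi$ is periodic modulo $\ell\calO$. The ring $\calO/\ell\calO$ is a product of finite fields, and the norm maps its units onto $(\Z/\ell\Z)^\times$. Hence $\psi$ has mean zero on $\grb/\ell\grb\cong\calO/\ell\calO$.\par
Replacing $Q$ by $cQ$ with $c\in\R_{>0}^n$ only rescales $x$. So we may assume that $Q(\nu+a)\in\ell\grb$ for all $\nu\in M$ and each of our ideals $\grb$. Fix $\grb$, and for $u\in\R_{>0}^n$ define
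\begin{equation*}
\Psi(u)=\sum_{\xi\in\grb^+}\psi(\xi)e^{-\Tr(u\xi)},\qquad\Theta(u)=\sum_{\nu\in M}e^{-\Tr(uQ(\nu+a))}.
\end{equation*}
On substituting $\xi=Q(\nu+a)+\xi'$, and noting that $\psi(\xi)=\psi(\xi')$ and $\psi(0)=0$, we find that
\begin{equation}\label{factor}
\sum_{\xi\in\grb^+}\psi(\xi)A(\xi)e^{-\Tr(u\xi)}=\Theta(u)\Psi(u).
\end{equation}

Assume now that the estimate in the lemma holds. We claim that
\begin{equation}\label{Psi}
\Psi(u)=o\big((\log T)^{n-1}\big)\qquad\mbox{as }T=1/Nu\to\infty.
\end{equation}
Since $\Psi$ is invariant under $U^+$, we may suppose that $u_p\asymp T^{-1/n}$ for all $p$. Then $\Theta(u)\gg T^{k/2}$. We insert $A(\xi)=\kappa(N\xi)^{k/2}+P(\xi)$ into (\ref{factor}).\par
To the first part we apply Poisson summation on the cosets of $\ell\grb$. The zero frequency drops out because $\psi$ has mean zero, and we are left with
\begin{equation*}
\sum_{\xi\in\grb^+}\psi(\xi)(N\xi)^{k/2}e^{-\Tr(u\xi)}\ll\sum_{0\neq m\in(\ell\grb\grd)^{-1}}\prod_p|u_p+2\pi im_p|^{-k/2-1}.
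\end{equation*}
Non-zero elements of $(\ell\grb\grd)^{-1}$ have $|Nm|\gg1$. So the number of them with $|m_p|\leq2^{j_p}u_p$ for all $p$ is zero unless $2^{|j|}\gg T$, and is $O(2^{|j|}/T)$ in that case. The last sum is therefore
\begin{equation*}
\ll\sum_{j:\,2^{|j|}\gg T}(2^{|j|}/T)^{-k/2}\ll(\log T)^{n-1}.
\end{equation*}

For the second part, our assumption and the monotonicity of $A$ give
\begin{equation*}
|P(\xi)|\leq\eps(N\xi)^{k/2-1}(\log(2+N\xi))^{n-1}+O_\eps(1)
\end{equation*}
for every $\eps>0$. We have $N\xi\leq T(\Tr(u\xi))^n$ and $\sum_{\xi\in\grb^+}e^{-\Tr(u\xi)/2}\ll T$. Hence
\begin{equation*}
\sum_{\xi\in\grb^+}|P(\xi)|e^{-\Tr(u\xi)}\ll\eps T^{k/2}(\log T)^{n-1}+O_\eps(T).
\end{equation*}
As $k\geq3$, division by $\Theta(u)$ in (\ref{factor}) proves (\ref{Psi}).\par
For $\Re s>1$, unfolding gives
\begin{equation*}
\Gamma(s)^nL_\grb(s)=\int_{\R_{>0}^n/U^+}\Psi(u)(Nu)^s\frac{\d u}{Nu}.
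\end{equation*}
The norm map on $\R_{>0}^n/U^+$ has compact kernel, and $\Psi(u)$ decays rapidly as $Nu\to\infty$. By (\ref{Psi}) the integral is thus holomorphic for $\Re s>0$. Since $\int_1^\infty(\log T)^{n-1}T^{-s-1}\d T=(n-1)!\,s^{-n}$, it is $o(s^{-n})$ as $s\to0^+$. Hence $L_\grb(s)\to0$ as $s\to0^+$, for every $\grb$. By (\ref{classes}) this contradicts (\ref{nonvan}).
\end{proof}

\section{Proof of the main theorems}
We return to the notation of section 5. For $v\in V$ put $s(v)=Q(v)/x$, and define measures on $\R^n$ by
\begin{equation*}
\int F\d\mu_1=\sum_{v\in\Lambda+a}F(s(v))e^{-\pi\Tr s(v)},\qquad\int F\d\mu_0=\frac1{d(\Lambda)}\int_VF(s(v))e^{-\pi\Tr s(v)}\d v.
\end{equation*}
Then $P(x)=\int G\d(\mu_1-\mu_0)$. With $z=(2\xi+i)/x$ we have $\widehat\mu_1(\xi)=\theta(z)$ and $\widehat\mu_0(\xi)=\theta_0(z)$. In particular $I(j)\asymp2^{|j|}\calE(j)$, and $\Vert\widehat\mu_0\Vert_1\ll X^{k/2}$ because $k\geq3$.\par
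Let $Z\geq1$ and define $J$ by $ZX/2<2^J\leq ZX$. Lemma \ref{smooth} gives
\begin{equation}\label{main1}
P(x)\ll\sum_{\lambda(j)\leq Z}\calE(j)+Z^{-1}X^{k/2-1}J^{n-1}.
\end{equation}
Each value of $\lambda(j)$ is taken by $O(J^{n-1})$ of these indices $j$. If $k\geq5$, then $k/2-2\geq1/2$, and we may sum the bound of Lemma \ref{Ej} over $\lambda(j)<Z^{-1}$ as a geometric series. This leads to
\begin{equation}\label{main2}
P(x)\ll\sum_{Z^{-1}\leq\lambda(j)\leq Z}\calE(j)+Z^{-1/2}X^{k/2-1}J^{n-1}+X^{k/4}J^n,
\end{equation}
with an implied constant independent of $Z$.

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $Z=1$, so that $J\ll\log X$. For $k\geq5$ the sum in (\ref{main2}) has $O(J^{n-1})$ terms, and each is $O(X^{k/2-1})$ by Lemma \ref{Ej}. Since $k/4<k/2-1$, the last term of (\ref{main2}) is admissible as well. For $k=3$ and $k=4$ we insert the second bound of Lemma \ref{Ej} into (\ref{main1}).
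\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Part (i) is Lemma \ref{lower}. For part (ii) fix $Z$ and let $X\to\infty$, so that $J\sim\log X/\log2$. The sum in (\ref{main2}) has $O_Z(J^{n-1})$ terms, each of size $O(X^{k/2-1})$. For fixed $B$, only $O_{Z,B}(J^{n-2})$ of them have $\min_pj_p\leq B$; if $n=1$ there are eventually none. By Lemma \ref{irr} all the other terms are at most $\eps X^{k/2-1}$, provided that $B$ is large in terms of $\eps$ and $Z$. Hence the sum is $o(X^{k/2-1}J^{n-1})$, and
\begin{equation*}
\limsup_{X\to\infty}\ \sup_a\frac{|P(x)|}{X^{k/2-1}(\log X)^{n-1}}\ll Z^{-1/2}.
\end{equation*}
We conclude by letting $Z\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
All limits are taken as $\min_px_p\to\infty$. For $i=0,1$ let $m_i$ be the image of $X^{1-k/2}\mu_i$ under $s\mapsto u=x(s-1)$. The measure $m_0$ has the density
\begin{equation*}
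\Big(\frac k2\Big)^n\kappa\prod_ps_p^{k/2-1}e^{-\pi s_p},\qquad s=1+u/x>0.
\end{equation*}
This is uniformly bounded and tends pointwise to $c_0=(k/2)^n\kappa e^{-\pi n}$.\par
Let $F$ be continuous and integrable, with $\widehat F$ supported in $[-C,C]^n$. Let $j^0_p$ be the least integer with $2^{j^0_p}\geq Cx_p$, so that $\lambda(j^0)\asymp_C1$. The Fourier transform of $s\mapsto F(x(s-1))$ is $O_F(X^{-1})$ and is supported in $\bigcup_{j\leq j^0}R_j$. Therefore
\begin{equation*}
\int F\d(m_1-m_0)\ll_FX^{-k/2}\sum_{j\leq j^0}I(j)\ll_F\sum_{0\leq l\leq j^0}2^{-|l|}\,\frac{\calE(j^0-l)}{X^{k/2-1}}.
\end{equation*}
The quotients on the right are bounded by Lemma \ref{Ej}, and for each fixed $l$ they tend to zero by Lemma \ref{irr}. By dominated convergence we deduce that $\int F\d m_1\to c_0\int F\d u$.\par
We apply this to $F(u)=\Omega(u)e(\xi\cdot u)$, where $\Omega(u)=\prod_p\omega(u_p)$ and $\xi\in\R^n$ is arbitrary. By L\'evy's continuity theorem the finite positive measures $\Omega\d m_1$ converge weakly to $c_0\Omega\d u$. As $\Omega$ is continuous and positive, it follows that
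\begin{equation*}
m_1\Big(\prod_p(0,\delta_p]\Big)\to c_0\,\delta_1\cdots\delta_n.
\end{equation*}
The left hand side is a sum over the vectors counted in the theorem, and each of them contributes $X^{1-k/2}(e^{-\pi n}+o(1))$. This gives the asserted formula.
\end{proof}

\section{Examples and comparison to the case $K=\Q$}
Let $r_k(\xi)$ be the number of representations of $\xi\in\calO$ as a sum of $k$ squares in $\calO$. For $k\geq5$, Theorem \ref{thm1} gives
\begin{equation*}
\sum_{\substack{\xi\in\calO\\ 0\leq\xi\leq x}}r_k(\xi)=\frac{\pi^{nk/2}}{\Gamma(k/2+1)^n\disc(K)^{k/2}}X^{k/2}+O\big(X^{k/2-1}(\log X)^{n-1}\big),
\end{equation*}
and by Theorem \ref{thm2} the error term cannot be replaced by anything of smaller order. For $k=5$ the exponent in the error term is $3/2$ over every totally real field. The bound (\ref{rausch}) gives $2+\eps$ over quadratic fields and $15/7+\eps$ over cubic fields, and its exponent tends to the trivial value $5/2$ as $n\to\infty$.\par

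For $n=1$ and $k\geq5$, our upper bounds and Theorem \ref{thm3} reduce to results of G\"otze \cite{Goe04}. For $n\geq2$ rationality is a joint condition on the $n$ forms. As an example let $K$ be quadratic and take
\begin{equation*}
Q_1=\xi_1^2+\cdots+\xi_4^2+\xi_5^2,\qquad Q_2=\xi_1^2+\cdots+\xi_4^2+2\xi_5^2.
\end{equation*}
If $Q$ were rational, then evaluation at the first and last unit vectors would show that $(1,2)\in K$, which is absurd. So Theorem \ref{thm3} applies, although both forms have coefficients in $\Z$.\par

Finally, let $K'$ be a totally imaginary quadratic extension of $K$. Then $\calO_{K'}^m$ is an $\calO$-module of rank $2m$, and a positive definite Hermitian form in $m$ variables at a place of $K'$ is a real quadratic form in $2m$ variables at the corresponding place of $K$. Our theorems therefore also solve the ellipsoid problem for Hermitian forms in $m\geq3$ variables over CM fields.

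\end{document}
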